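\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\renewcommand\d{\partial}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\bU{\overline U}
\newcommand\bV{\overline V}
\newcommand\one{\mathbf 1}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Global stability of smooth hydraulic shock profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
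We prove that every smooth hydraulic shock profile of the inviscid Saint-Venant equations attracts, in $L^1$ and up to a translation, all bounded entropy solutions whose data differ from it by a perturbation with integrable envelope. The perturbation may be arbitrarily large and rough, and the solution may contain shocks and dry regions. The rate of convergence is determined by the tail of the data; for the dam-break problem it is exponential. The proof rests on a one-sided comparison principle and a Harnack inequality for entropy solutions, which replace the $L^1$ contraction of the scalar theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

In this paper we show that smooth hydraulic shock profiles, the monoclinal flood waves of river hydraulics, are globally asymptotically stable throughout their range of existence. A localized disturbance of such a wave, however large, leaves in the end only a shift, fixed by the volume of water it carries. In particular, the solution of the dam-break problem between the two endstates converges exponentially to the wave.

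We consider the inviscid Saint-Venant equations with slope and Ch\'ezy friction,
\begin{equation}\label{sv}
\begin{aligned}
\d_th+\d_xq&=0,\\
\d_tq+\d_x\Big(\frac{q^2}{h}+\frac{h^2}{2F^2}\Big)&=h-u|u|,
\end{aligned}
\end{equation}
for the depth $h\ge0$ and the discharge $q=hu$. The Froude number is taken in the range $0<F<2$, in which the uniform flows $q=h^{3/2}$ are stable. System \eqref{sv} is a genuinely nonlinear $2\times2$ relaxation system \cite{W,L}, whose equilibrium equation is the kinematic wave equation $\d_th+\d_xh^{3/2}=0$. A \emph{hydraulic shock profile} is a traveling wave
\begin{equation}\label{prof}
(h,q)=\bU(x-ct),\qquad \bU=(H,Q),\qquad H(-\infty)=H_L>H_R=H(+\infty)>0,
\end{equation}
joining two uniform flows. Its speed is $c=(H_L^{3/2}-H_R^{3/2})/(H_L-H_R)$. By \cite[Prop.~1.1]{YZ}, a profile exists for all $H_L>H_R>0$, and it is smooth precisely when
\begin{equation}\label{range}
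\frac{H_L}{H_R}<\frac{1+2F+\sqrt{1+4F}}{2F^2}.
\end{equation}
At equality it has a corner, and beyond it a subshock. Condition \eqref{range} allows depth ratios up to about $2.6$ for $F=1$, $7.5$ for $F=0.5$, and $119$ for $F=0.1$.

The classical expectation \cite{LW,St,W} is that a flood entering a long channel organizes itself into the wave \eqref{prof}, whatever its initial shape. The stability theory developed for this problem is local. Following work of Liu \cite{L} on weak waves, Mascia and Zumbrun \cite{MZ1,MZ2} showed that spectrally stable smooth relaxation profiles are stable under small perturbations in $H^2\cap L^1$. Yang and Zumbrun \cite{YZ} extended this to hydraulic shocks with subshocks, and the spectral hypothesis for \eqref{sv} was proved by Sukhtayev, Yang and Zumbrun \cite{SYZ}; see \cite{FRYZ,B} for later developments. In these results the perturbation is so small that no new shock forms. They do not apply to a dam break, whose data are discontinuous and differ from the profile by an amount comparable to its amplitude.

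\subsection{Main results}\label{s:main}
For large data one must work with weak solutions. Where $h>0$, set
\begin{equation}\label{RI}
a=\frac{\sqrt h}{F},\qquad w=2a+u,\qquad z=2a-u,\qquad s=1-\frac{u|u|}{h}.
\end{equation}
Thus $a$ is the sound speed, $w$ and $z$ are Riemann invariants, and the source in \eqref{sv} is $hs$. The weak entropy pairs of the first-order part of \eqref{sv} are given \cite{LPT} by
\begin{equation}\label{ent}
\eta_g=\int g(\xi)\chi\,d\xi,\qquad \psi_g=\int\frac{\xi+u}{2}\,g(\xi)\chi\,d\xi,\qquad
\chi=\frac{F^2}{2\pi}\big((w-\xi)(\xi+z)\big)_+^{1/2},
\end{equation}
and $\eta_g$ is convex in $U=(h,q)$ when $g$ is convex. The choices $g=1$ and $g=\xi$ give $h$ and $q$. We call $U$ \emph{bounded} if $0\le h\le B$ and $|q|\le Bh$ for some constant $B$.

\begin{definition}\label{d:ent}
A bounded measurable $U$ is an \emph{entropy solution} with data $U_0$ if it is a weak solution of \eqref{sv} with these data, the friction term being any bounded function on the dry set $\{h=0\}$, and
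\begin{equation}\label{entineq}
\iint\big(\eta_g\,\d_t\varphi+\psi_g\,\d_x\varphi+s\,\eta_{g'}\,\varphi\big)\,dx\,dt+\int\eta_g(U_0)\varphi(x,0)\,dx\ge0
\end{equation}
for all convex $g\in C^1(\R)$ with $g'(0)=0$ and all compactly supported Lipschitz $\varphi\ge0$. The integrands are taken to be zero where $h=0$.
\end{definition}

In the absence of dry regions the normalization $g'(0)=0$ is immaterial, and this is the usual notion of \cite{LPT,LPS}. Global entropy solutions exist for all bounded data (Appendix \ref{s:exist}). We do not use uniqueness, $BV$ bounds, or traces. Localization is measured by the \emph{envelope}
\[
v^*(x):=\esssup_{|y-x|\le1}|v(y)|.
\]
One has $v^*\in L^1$ if $v\in L^1\cap BV$, or if $|v(x)|\le C(1+|x|)^{-r}$ with $r>1$.

\begin{theorem}\label{main}
Let $0<F<2$ and let $\bU$ be a hydraulic shock profile satisfying \eqref{range}. Let $U_0=(h_0,q_0)=\bU+v_0$ be any bounded data with $v_0^*\in L^1$, and set
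\[
x_\infty:=\frac1{H_L-H_R}\int(h_0-H)\,dx.
\]
Then every entropy solution $U$ with data $U_0$ satisfies, for $t\ge0$,
\begin{equation}\label{mainest}
\begin{aligned}
\big|U(\cdot,t)-\bU(\cdot-ct-x_\infty)\big|_{L^1}&\le C_U\big(e^{-\gamma t}+|v_0^*|_{L^1(|x|\ge\gamma t)}\big),\\
\big|\big(h(\cdot,t)-H(\cdot-ct-x_\infty)\big)_+\big|^2_{L^\infty}&\le C_U\big(e^{-\gamma t}+|v_0^*|_{L^1(|x|\ge\gamma t)}\big).
\end{aligned}
\end{equation}
If $|v_0^*|_{L^1}$ is sufficiently small, then also $|U(\cdot,t)-\bU(\cdot-ct)|_{L^1}\le C|v_0^*|_{L^1}$ for all $t\ge0$. Here $\gamma>0$ and $C$ depend only on $F,H_L,H_R$, while $C_U$ may depend on the solution.
\end{theorem}

Convergence in $L^p$, $1<p<\infty$, follows by interpolation. For perturbations decaying like $|x|^{-r}$ the rate in $L^1$ is $t^{1-r}$. For exponentially decaying ones it is exponential, which gives the following.

\begin{corollary}[Dam break]\label{dam}
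Let $0<F<2$ and let $H_L>H_R>0$ satisfy \eqref{range}. Suppose that $U_0$ is bounded and equals $(H_L,H_L^{3/2})$ near $-\infty$ and $(H_R,H_R^{3/2})$ near $+\infty$. Then every entropy solution converges exponentially in $L^1$ to a translate of the hydraulic shock \eqref{prof}.
\end{corollary}

The mechanism behind these results is an order structure. For a state $U$ and a pair of positive numbers $V=(W,Z)$, write
\begin{equation}\label{order}
U\preceq V\quad\text{if}\quad h(2a-Z)\le q\le h(W-2a),
\end{equation}
that is, if either $h=0$, or $w\le W$ and $z\le Z$. Let $\bV=(\overline W,\overline Z)$ be the Riemann invariants of $\bU$; we shall see that they are positive.

\begin{theorem}\label{harnackthm}
Let $\bU$ be as in Theorem \ref{main}, and let $U$ be an entropy solution with $U_0\preceq\bV$. Then $U(\cdot,t)\preceq\bV(\cdot-ct)$ for all $t\ge0$. Moreover, there are $\theta>0$ and $C(t)<\infty$, independent of $U$, such that
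\[
H(x)-h(x+ct,t)\ge\frac1{C(t)}\int_{|y-x|\le\theta t}\big(H(y)-h_0(y)\big)\,dy\qquad\text{for a.e. }x.
\]
\end{theorem}

\subsection{Discussion and open problems}\label{s:disc}
Stability of shock profiles under arbitrary $L^1$ perturbations is known for scalar viscous conservation laws, by work of Osher and Ralston \cite{OR} and Freist\"uhler and Serre \cite{FS}. There are counterparts for semilinear relaxation systems of Jin--Xin type \cite{MN,Se}. These rely on $L^1$ contraction and comparison between arbitrary solutions, properties that the equations of gas dynamics do not have. For quasilinear systems, the relative entropy method treats large perturbations of inviscid shocks \cite{LV} and of weak viscous shocks \cite{KV}, and large solutions of the damped Euler equations are known to approach diffusion waves \cite{HMP}. So far as we know, Theorem \ref{main} is the first result giving $L^1$ convergence of arbitrarily large solutions to a shock profile of a genuinely nonlinear relaxation system. For smooth profiles it also gives a form of the $L^1$ decay at a tail-dependent rate asked for in \cite[\S1.2]{YZ}.

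Our starting point is that half of the comparison principle survives. Shocks can violate lower bounds on $(w,z)$, but they respect upper bounds. An explicit inequality along the profile (Lemma \ref{l:prof}) shows that $\bV$, and every smooth solution near it, is an upper barrier for \emph{all} entropy solutions. One side suffices because mass is conserved: if $U\preceq V$, the $L^1$ distance from $U$ to $V$ is controlled by the difference of their masses.

The second ingredient is the Harnack inequality. By placing the potential of the mass difference inside the barrier, we turn an integral deficit into a pointwise one. The barrier can then be lowered by a smooth function carrying a fixed fraction of the mass difference, and restarted. Repeating this produces smooth solutions close to the profile that approximate the rough solution $U$ with geometrically decreasing error. To find a first barrier we construct a dissipative entropy that vanishes below the upstream state. No Evans function information is used.

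Several tools come from earlier work. Constant invariant regions go back to \cite{CCS}, and their derivation from the entropies \eqref{ent} to \cite{LPT}. Invariant regions depending on $x$, and on integrals of the solution, were used by Tsuge \cite{T1,T2} to construct bounded and time-periodic solutions of the Euler equations. Entropies compatible with relaxation were introduced in \cite{CLL}. Improving a barrier repeatedly by a strong maximum principle is the squeezing idea of reaction--diffusion theory \cite{FM,Ch}. Our linear decay estimate follows the proof of Harris' ergodic theorem in \cite{HM,CM}, and the accompanying $L^\infty$ bound is a relative of the damping estimates of \cite{MZ2,YZ,B}.

We do not treat profiles with a subshock, nor the degenerate profile at equality in \eqref{range}. Their global stability remains open. Once a subshock is present, nearby translates of the profile are no longer ordered (Remark \ref{r:sub}), so a further idea is needed. It would also be interesting to replace $v_0^*\in L^1$ by $v_0\in L^1$, and to treat other friction laws, such as Manning's, for which the scale invariance used in Section \ref{s:over} is lost.

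\section{Riemann invariants and barriers}\label{s:bar}

From now on we work in the frame moving with speed $c$, writing $x$ for $x-ct$ and $j=q-ch$ for the mass flux. In Sections \ref{s:def} and \ref{s:comp} the number $c$ may be arbitrary. \emph{Smooth} means $C^\infty$, with the function and all its derivatives bounded on bounded time intervals.

\subsection{Barriers}\label{s:def}
For smooth solutions with $h>0$, \eqref{sv} is equivalent to
\begin{equation}\label{diag}
w_t+\lambda_+w_x=s,\quad z_t+\lambda_-z_x=-s,\qquad
\lambda_+=\frac{3w-z}4-c,\quad\lambda_-=\frac{w-3z}4-c;
\end{equation}
here $\lambda_\pm=u\pm a-c$. In terms of the local Froude number $f=u/a=2(w-z)/(w+z)$ we have $s=1-f|f|/F^2$, and, for $f>0$,
\begin{equation}\label{ds}
s_w=-\frac{f(2-f)}{2F^2a},\qquad s_z=\frac{f(2+f)}{2F^2a}.
\end{equation}
The uniform flow of depth $r^2$ has Riemann invariants
\[
E(r):=r(\omega_+,\omega_-),\qquad \omega_\pm:=2/F\pm1>0.
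\]
We denote smooth solutions of \eqref{diag} by $V=(W,Z)$, and the associated quantities by $h_V$, $a_V$, $j_V$, and so on. They are entropy solutions, and between two of them $\preceq$ is the componentwise order. We set $\one=(1,1)$.

An entropy solution has a representative that is weakly-$*$ continuous in $t$, which we always use. Since \eqref{order} defines a closed convex set of states, a relation $U\preceq V$ with $V$ continuous that holds for almost every time holds for every time. We call $t_0$ \emph{regular} if $t_0=0$ or $t_0$ is a Lebesgue point of $t\mapsto U(t)\in L^1_{loc}$. Almost every time is regular, and \eqref{entineq} holds with any regular time as initial time.

\begin{definition}\label{d:bar}
Let $0<\theta<1$. A smooth solution $V=(W,Z)$ of \eqref{diag} is a \emph{$\theta$-barrier} if at every point $\theta\le W,Z\le1/\theta$, $|V_x|\le1/\theta$, $\pm\lambda_\pm(V)\ge\theta$, and
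\begin{equation}\label{bar}
\begin{aligned}
s(W,z)-s(W,Z)-\tfrac14(Z-z)W_x&\le-\theta(Z-z)&&\text{for all }z\in(-W,Z],\\
s(W,Z)-s(w,Z)+\tfrac14(W-w)Z_x&\le-\theta(W-w)&&\text{for all }w\in(-Z,W].
\end{aligned}
\end{equation}
\end{definition}

Letting $z\to Z$ and $w\to W$, we see that a $\theta$-barrier satisfies
\begin{equation}\label{k}
k_-:=s_z(V)+\tfrac14W_x\ge\theta,\qquad k_+:=-s_w(V)-\tfrac14Z_x\ge\theta.
\end{equation}

\begin{lemma}\label{l:gap}
Let $U$ be an entropy solution and $V$ a $\theta$-barrier, with $U\preceq V$ for $t_0\le t\le t_1$. Set
\[
\rho:=h_V-h,\qquad p_+:=W-w,\qquad p_-:=Z-z.
\]
Then $\rho\ge0$ and $|j_V-j|\le\Lambda\rho$, and $\rho$ is comparable to $p_++p_-$ where $h>0$, with constants depending only on $F$ and $\theta$. The \emph{gap} $\int\rho\,dx$ is independent of $t$, and for $R\ge0$,
\begin{equation}\label{tail}
\int_{|x|\ge R+\Lambda(t-t_0)}\rho(x,t)\,dx\le\int_{|x|\ge R}\rho(x,t_0)\,dx.
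\end{equation}
\end{lemma}

\begin{proof}
Where $h>0$, the pointwise claims follow from $p_\pm\ge0$ and
\[
p_++p_-=4(a_V-a),\qquad\rho=F^2(a_V+a)(a_V-a),\qquad j_V-j=(u_V-c)\rho+\tfrac12h(p_+-p_-).
\]
Where $h=0$ they are trivial. The others follow by integrating $\rho_t+(j_V-j)_x=0$ over trapezoids whose sides have speed $\pm\Lambda$.
\end{proof}

\subsection{Hydraulic shock profiles as barriers}
We recall from \cite[\S2]{YZ} that the mass flux along the profile is constant, $Q-cH=-J$, with $J=H_R^{3/2}\nu^2/(\nu+1)$ and $\nu=\sqrt{H_L/H_R}$. Any smooth stationary solution with this flux and $q>0$ satisfies
\begin{equation}\label{ode}
H'=\frac{F^2(H-H_L)(H-H_R)(H-H_3)}{H^3-F^2J^2},\qquad H_3<H_R.
\end{equation}
Condition \eqref{range} is equivalent to $\mu:=FJH_R^{-3/2}<1$. Under it, $H$ decreases from $H_L$ to $H_R$, and for some $\kappa>0$ the profile and all its derivatives approach their limits at rate $e^{-\kappa|x|}$.

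\begin{lemma}\label{l:prof}
\textup{(i)} Assume \eqref{range}. There is $\theta>0$ such that any smooth solution which, at each time, is sufficiently close in $W^{1,\infty}$ to a translate of $\bV$ is a $\theta$-barrier.

\textup{(ii)} The constant $E(r)$ is a $\theta$-barrier in the frame $c=r$, with $\theta$ uniform for $r$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
Along the profile put $r=\sqrt{H/H_R}\in[1,\nu]$. From $Q=cH-J$ and $c=\sqrt{H_R}+J/H_R$,
\[
f=\frac Fr+\mu\Big(\frac1r-\frac1{r^3}\Big),\qquad\lambda_\pm=a\Big(\pm1-\frac\mu{r^3}\Big).
\]
In particular $\pm\lambda_\pm>0$. Convexity of $h^{3/2}$ gives $Q\ge H^{3/2}$, that is, $f\ge F$. Since $F<2$ and $\mu<1$, we also have $f<3/r-1/r^3\le2$. Hence, endstates included,
\begin{equation}\label{mono}
\overline W>\overline Z=a(2-f)>0,\qquad \overline W'=s/\lambda_+\le0,\qquad\overline Z'=-s/\lambda_-\le0.
\end{equation}
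The main point is that the profile is not too steep. Indeed
\[
f-F\le\frac\mu r-\frac\mu{r^3}\le\frac{\lambda_+}a,\qquad\text{so}\qquad
|\overline W'|=\frac{(f-F)(f+F)}{F^2\lambda_+}\le\frac{2f}{F^2a},
\]
and \eqref{ds} yields $k_-\ge f(1+f)/(2F^2a)>0$.

A solution $W^{1,\infty}$-close to a translate of $\bV$ therefore takes values in a fixed compact subset of $\{W>Z>0\}$, has $k_-$ and $\pm\lambda_\pm$ bounded below by a positive constant, and has $(Z_x)_+$ small. The same holds in case (ii).

On $(-W,W)$ the function $z\mapsto f(W,z)$ is positive and convex, so $z\mapsto s(W,z)$ is concave. The left side of the first inequality in \eqref{bar} is thus at most $-k_-(Z-z)$. For the second, note that $f(w,Z)$ is strictly increasing in $w$ and tends to $-\infty$ as $w\downarrow-Z$. The quotient $(s(w,Z)-s(W,Z))/(W-w)$ is therefore positive, tends to $+\infty$ as $w\downarrow-Z$, and tends to $-s_w(V)>0$ as $w\uparrow W$. By compactness it has a uniform positive lower bound, which dominates $(Z_x)_+$.
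\end{proof}

\begin{remark}\label{r:sub}
Across a Lax $2$-shock from $U_l$ to $U_r$ one has $u_l-u_r>2(a_l-a_r)>0$, so $w$ jumps down while $z$ jumps up. The monotonicity in \eqref{mono} thus fails for every profile with a subshock.
\end{remark}

\section{Comparison principle and Harnack inequality}\label{s:comp}

\subsection{Comparison principle}
Let $U$ be an entropy solution. For a Lipschitz pair $(W,Z)$, which may itself depend on $U$, define on $\{h>0\}$ the \emph{residuals}
\begin{equation}\label{res}
\Phi_+:=s(U)-W_t-\lambda_+(U)W_x,\qquad\Phi_-:=-s(U)-Z_t-\lambda_-(U)Z_x,
\end{equation}
and the excess $d:=(w-W)_++(z-Z)_+$. Let $\Lambda_U$ be an upper bound for $|u|+a+|c|$.

\begin{lemma}\label{l:comp}
Let $t_0$ be regular, and let $W,Z$ be bounded Lipschitz functions on $\R\times[t_0,t_1]$ with a positive lower bound. Suppose that for each $\underline h>0$ there is $C$ such that, almost everywhere on $\{h\ge\underline h\}$,
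\begin{equation}\label{hyp}
\Phi_+\le Cd\quad\text{where }w>W,\qquad\Phi_-\le Cd\quad\text{where }z>Z.
\end{equation}
If $U\preceq(W,Z)$ at time $t_0$ on an interval $(x_1,x_2)$, possibly unbounded, then the same holds at time $t\in[t_0,t_1]$ on $(x_1+\Lambda_U(t-t_0),\,x_2-\Lambda_U(t-t_0))$.
\end{lemma}

\begin{proof}
Write $\lambda(\xi)=(\xi+u)/2-c$, and let
\[
\eta:=\int\big((\xi-W)_+^4+(-\xi-Z)_+^4\big)\chi\,d\xi,
\]
with $\psi$ the same integral weighted by $\lambda(\xi)$. Since $\chi$ is supported on $[-z,w]$, we have $|\psi|\le\Lambda_U\eta$, and $\eta=0$ exactly when $U\preceq(W,Z)$.

For $k>0$, apply \eqref{entineq} with $g=(\xi-k)_+^2$ and test function $(k-W)_+\varphi$, and with $g=(-\xi-k)_+^2$ and test function $(k-Z)_+\varphi$. Integrate in $k$, using
\[
12\int_0^\infty(\xi-k)_+^2(k-W)_+\,dk=(\xi-W)_+^4.
\]
We obtain, in the weak sense and including the initial value at $t_0$,
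\begin{equation}\label{etaeq}
\eta_t+\psi_x\le4\int(\xi-W)_+^3\big[s-W_t-\lambda(\xi)W_x\big]\chi\,d\xi
+4\int(-\xi-Z)_+^3\big[-s-Z_t-\lambda(\xi)Z_x\big]\chi\,d\xi,
\end{equation}
the right side being zero where $h=0$.

The first integral vanishes unless $w>W$. If $w>W$ and $h$ is small, then $u=w-2a$ is positive and bounded away from zero, so $s\le1-1/(Ch)$ and the bracket is negative. Likewise, if $z>Z$ and $h$ is small, then $u$ is negative and bounded away from zero, and the second bracket is negative. The right side of \eqref{etaeq} is thus nonpositive on $\{h<\underline h\}$, for some $\underline h>0$.

Now let $h\ge\underline h$. On the support of the first integrand $|\lambda(\xi)-\lambda_+|=(w-\xi)/2\le d$, and on that of the second $|\lambda(\xi)-\lambda_-|=(\xi+z)/2\le d$. By \eqref{hyp}, both brackets are at most $Cd$ there. The kernel $\chi$ vanishes like a square root at the ends of $[-z,w]$, an interval whose length $4a$ is bounded above and below. Hence the right side of \eqref{etaeq} is at most $Cd\cdot d^{9/2}$, while $\eta\ge d^{11/2}/C$.

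We conclude that $\eta_t+\psi_x\le C\eta$. The claim follows by integrating over bounded trapezoids and applying Gronwall's inequality.
\end{proof}

\begin{corollary}\label{c:comp}
The conclusion of Lemma \ref{l:comp} holds for every $\theta$-barrier $V=(W,Z)$.
\end{corollary}

\begin{proof}
Since $V$ solves \eqref{diag},
\begin{equation}\label{res2}
\begin{aligned}
\Phi_+&=s(w,z)-s(V)-\big(\lambda_+(w,z)-\lambda_+(V)\big)W_x,\\
\Phi_-&=s(V)-s(w,z)-\big(\lambda_-(w,z)-\lambda_-(V)\big)Z_x.
\end{aligned}
\end{equation}
Viewed as functions of $(w,z)$, these are bounded and Lipschitz on bounded sets away from $h=0$. The left sides of \eqref{bar} are $\Phi_+(W,z)$ and $\Phi_-(w,Z)$. It suffices to check \eqref{hyp} when $d$ is small in terms of $\underline h$. If $w>W$, the state $(W,\min\{z,Z\})$ then lies within $d$ of $(w,z)$ and away from $h=0$, and $\Phi_+\le0$ at this state. Thus $\Phi_+\le Cd$. The case $z>Z$ is symmetric.
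\end{proof}

\subsection{Harnack inequality}

\begin{proposition}\label{p:harnack}
Let $t_0$ be regular, let $V$ be a $\theta$-barrier on $\R\times[t_0,t_0+T]$, and suppose that $U(t_0)\preceq V(t_0)$. Then on this strip $\rho=h_V-h$ satisfies
\begin{equation}\label{harnack}
\rho(x,t)\ge\frac1C\int_{|y-x|\le\theta(t-t_0)}\rho(y,t_0)\,dy,\qquad C=C(F,\theta,T).
\end{equation}
Moreover, given $0\le\phi\in C_c^\infty(-R,R)$, there is $\eps_0=\eps_0(F,\theta,T,\phi)>0$ such that
\begin{equation}\label{lower}
U(t)\preceq V(t)-\eps\,\big(\phi*\rho(t_0)\big)\one\qquad\text{for }0\le\eps\le\eps_0,\quad R/\theta+2\le t-t_0\le T.
\end{equation}
\end{proposition}

\begin{proof}
By Corollary \ref{c:comp}, $U\preceq V$ on the strip. We use the notation of Lemma \ref{l:gap}. Where $h>0$, the residuals \eqref{res2} satisfy
\begin{equation}\label{slack}
\Phi_\pm\le C_1p_\pm-\theta p_\mp\qquad\text{if }p_\pm\le\theta/2,
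\end{equation}
with $C_1=C_1(F,\theta)$. Indeed, if $p_+\le\theta/2$, then $w\ge\theta/2$, and as before $\Phi_+\to-\infty$ uniformly as $h\to0$, while $p_-$ stays bounded. For $h$ bounded below, \eqref{slack} follows from \eqref{bar} and Lipschitz continuity in $w$. The other sign is symmetric.

Let $0\le G_\pm\le\theta/2$ be Lipschitz. By Lemma \ref{l:comp} and \eqref{slack}, the relation $U\preceq(W-G_+,Z-G_-)$ propagates from a regular time provided that, almost everywhere on $\{h>0\}$,
\begin{equation}\label{crit}
C_1p_\pm-\theta p_\mp+\big(\d_t+\lambda_\pm(U)\d_x\big)G_\pm\le0\qquad\text{where }p_\pm<G_\pm.
\end{equation}
We apply this twice.

\medskip
({\it Proof of \eqref{harnack}.}) By conservation of mass there is a Lipschitz function $D$ with $D_x=\rho$ and $D_t=j-j_V$. By Lemma \ref{l:gap}, $|D_t|+|D_x|\le C(p_++p_-)$ where $h>0$. Let $X_\pm(x,t)$ be the position at time $t_0$ of the $\lambda_\pm(V)$-characteristic through $(x,t)$. Set $K=C_1+1$ and
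\[
G_\pm(x,t):=\delta e^{-K(t-t_0)}\Big(\pm\big(D(x,t)-D(X_\pm(x,t),t_0)\big)\Big)_+ .
\]
These functions are Lipschitz, vanish at $t=t_0$, and satisfy $G_\pm+|\d_xG_\pm|\le C\delta$. The term $D(X_\pm,t_0)$ is annihilated by $\d_t+\lambda_\pm(V)\d_x$, and $|\lambda_\pm(U)-\lambda_\pm(V)|\le p_++p_-$. Therefore
\[
\big(\d_t+\lambda_\pm(U)\d_x\big)G_\pm\le-KG_\pm+C\delta(p_++p_-).
\]
Fix $\delta$ with $C\delta\le\theta/2$. The left side of \eqref{crit} is then at most $K(p_\pm-G_\pm)$, so \eqref{crit} holds. We conclude that $p_\pm\ge G_\pm$ where $h>0$. When these two inequalities are added, the unknown value $D(x,t)$ cancels:
\[
p_++p_-\ge\delta e^{-KT}\big(D(X_-,t_0)-D(X_+,t_0)\big)=\delta e^{-KT}\int_{X_+}^{X_-}\rho(y,t_0)\,dy.
\]
Since $X_+\le x-\theta(t-t_0)$ and $X_-\ge x+\theta(t-t_0)$, this proves \eqref{harnack} where $h>0$. Where $h=0$, the left side of \eqref{harnack} is bounded below and the integral is bounded above, so it holds there too.

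\medskip
({\it Proof of \eqref{lower}.}) Choose a regular time $t'$ with $R/\theta\le t'-t_0\le R/\theta+1$, and put $\Gamma=\phi*\rho(t_0)$. By \eqref{harnack}, for $t'\le t\le t_0+T$ we have $\Gamma+|\Gamma'|\le C(p_++p_-)$ where $h>0$. Take $G_\pm=\eps(t-t')\Gamma$. Where $p_\pm<G_\pm$, the left side of \eqref{crit} is at most
\[
(C_1+\theta)G_\pm-\theta(p_++p_-)+C\eps(\Gamma+|\Gamma'|)\le(C\eps-\theta)(p_++p_-).
\]
For small $\eps$ this is nonpositive and $G_\pm\le\theta/2$. Hence $U\preceq V-\eps(t-t')\Gamma\one$, which gives \eqref{lower} since $t-t'\ge1$ there.
\end{proof}

Theorem \ref{harnackthm} is the case $V=\bV$, $t_0=0$ of Corollary \ref{c:comp} and Proposition \ref{p:harnack}.

\section{Linear estimates}\label{s:lin}

We next need a supply of global barriers that converge to the profile. In this section and the next, constants depend only on $F,H_L,H_R$, and $\theta$ is that of Lemma \ref{l:prof}(i). For a smooth pair $V=(W,Z)$ on $\R$, set
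\[
\dist(V):=\inf_y|V-\bV(\cdot-y)|_{L^\infty},\qquad\cR(V):=\big(s-\lambda_+W_x,\,-s-\lambda_-Z_x\big),
\]
so that \eqref{diag} reads $V_t=\cR(V)$. Since $\lambda_\pm\ne0$ along the profile, for $\dist(V)$ small and any $y$ we have the pointwise bound
\begin{equation}\label{nonchar}
|V_x-\bV'(\cdot-y)|\le C\big(|V-\bV(\cdot-y)|+|\cR(V)|\big).
\end{equation}
Throughout this section $V$ is a smooth solution, on a time interval starting at $0$, such that
\begin{equation}\label{close}
\dist(V(t))\le\delta_0,\qquad|V_t(t)|_{L^\infty}\le\delta_0,
\end{equation}
with $\delta_0$ sufficiently small. By \eqref{nonchar} and $H'(0)<0$, the equation $h_V(y(t),t)=H(0)$ defines a unique $y(t)$, and
\begin{equation}\label{center}
|V(t)-\bV(\cdot-y(t))|_{W^{1,\infty}}+|\dot y(t)|\le C\delta_0.
\end{equation}
In particular $V$ is a $\theta$-barrier.

\subsection{The linearized equations}
Linearizing \eqref{diag} about $V$ gives, with $k_\pm$ as in \eqref{k},
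\[
(\d_t+\lambda_+\d_x)\dot W=(s_w-\tfrac34W_x)\dot W+k_-\dot Z,\qquad
(\d_t+\lambda_-\d_x)\dot Z=k_+\dot W-(s_z-\tfrac34Z_x)\dot Z.
\]
From \eqref{diag}, $(\d_t+\lambda_+\d_x)a_V=\frac12a_VZ_x$ and $(\d_t+\lambda_-\d_x)a_V=-\frac12a_VW_x$. It follows that
\[
m=(m_+,m_-):=\tfrac12F^2a_V(\dot W,\dot Z)
\]
satisfies
\begin{equation}\label{lin}
\d_tm_\pm+\d_x(\lambda_\pm m_\pm)=\mp(k_+m_+-k_-m_-).
\end{equation}
The sum $m_++m_-$ is the corresponding variation of $h$, and we call its integral the \emph{mass} of $m$. Because $k_\pm>0$, system \eqref{lin} preserves nonnegativity. It also conserves mass, and hence the norm $|m|_{L^1}:=\int(|m_+|+|m_-|)\,dx$ is nonincreasing.

\begin{lemma}\label{l:damp}
Solutions of \eqref{lin} satisfy
\begin{equation}\label{damp}
|m(t)|_{L^\infty}\le C_2e^{-\theta t/2}|m(0)|_{L^\infty}+C_2|m(0)|_{L^1}.
\end{equation}
Moreover, for each $R$ and each $T$ sufficiently large in terms of $R$, there is $\alpha\in(0,1)$ such that nonnegative solutions satisfy
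\begin{equation}\label{doeblin}
m_+(x,T)\ge\alpha\,|m(0)|_{L^1(|\cdot-y(0)|\le R)}\qquad\text{for }|x-y(0)|\le1/2.
\end{equation}
\end{lemma}

\begin{proof}
By positivity and density we may assume that $m\ge0$ is smooth and compactly supported in $x$. Let $M(x,t)=\int_{-\infty}^x(m_++m_-)$. Along a $\lambda_\pm$-characteristic,
\begin{equation}\label{along}
\frac d{dt}\big(|\lambda_\pm|m_\pm\big)=-\Big(k_\pm-\frac{\d_t\lambda_\pm}{\lambda_\pm}\Big)|\lambda_\pm|m_\pm+|\lambda_\pm|k_\mp m_\mp,
\qquad\frac{dM}{dt}=\pm2a_Vm_\mp.
\end{equation}
By \eqref{k} and \eqref{close}, the coefficient in parentheses lies between $\theta/2$ and $C$. By the second identity, the time integral of $m_\mp$ along the characteristic is comparable to the absolute change of $M$, which is at most $|m(0)|_{L^1}$. This proves \eqref{damp}.

The same identities give $m_\pm(x,t)\ge\pm C^{-1}e^{-Ct}\big(M(x,t)-M(X_\pm,0)\big)$, where $X_\pm$ are the feet of the characteristics through $(x,t)$. Adding,
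\[
(m_++m_-)(x,t)\ge C^{-1}e^{-Ct}|m(0)|_{L^1(|\cdot-x|\le\theta t)}.
\]
Finally, \eqref{along} implies $\frac d{dt}(\lambda_+m_+)\ge-C\lambda_+m_++C^{-1}(m_++m_-)$. Integrating over $[T-1,T]$ gives \eqref{doeblin} once $\theta(T-1)\ge R+C$.
\end{proof}

\subsection{Decay for zero mass}

\begin{proposition}\label{p:lin}
There is $\gamma>0$ such that every $L^1$ solution of \eqref{lin} with zero mass satisfies
\begin{equation}\label{lindecay}
|m(t)|_{L^1}\le Ce^{-\gamma t}|m(0)|_{L^1}+2|m(0)|_{L^1(|x-y(0)|\ge\gamma t)}.
\end{equation}
\end{proposition}

\begin{proof}
({\it Drift toward the front.}) At either endstate let $b=(\lambda_+-\lambda_-)/(k_++k_-)$. By \eqref{ds} with $f=F$, we have there
\[
\lambda_+-k_+b=\lambda_-+k_-b=\tfrac32\sqrt H-c.
\]
This is the kinematic wave speed, positive at $H_L$ and negative at $H_R$. Write $\tilde x=x-y(t)$, and let $b(\tilde x)$ be smooth and equal to these two constants for $\tilde x\le-1$ and $\tilde x\ge1$ respectively. For small $\beta>0$ define the weights
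\[
\Omega_-=\cosh\beta\tilde x,\qquad\Omega_+=\cosh\beta\tilde x+\beta b(\tilde x)\sinh\beta\tilde x,
\]
and the time-dependent norm $|m|_\Omega=\int(\Omega_+|m_+|+\Omega_-|m_-|)\,dx$. For $m\ge0$ we have $\frac d{dt}|m|_\Omega=\int(L_+m_++L_-m_-)\,dx$, where
\[
L_\pm=(\d_t+\lambda_\pm\d_x)\Omega_\pm\mp k_\pm(\Omega_+-\Omega_-)
=\beta(\lambda_\pm-\dot y\mp k_\pm b)\sinh\beta\tilde x+O(\beta^2\cosh\beta\tilde x).
\]
By \eqref{center}, for $|\tilde x|$ large the factor $\lambda_\pm-\dot y\mp k_\pm b$ is bounded away from zero and has sign opposite to $\tilde x$. Since $|\sinh|\ge\cosh-1$, fixing $\beta$ small gives $L_\pm\le-\gamma_0\Omega_\pm+C$ with $\gamma_0>0$. Splitting the data into positive and negative parts, we obtain for all solutions
\begin{equation}\label{drift}
|m(t)|_\Omega\le e^{-\gamma_0t}|m(0)|_\Omega+K|m(0)|_{L^1},
\end{equation}
with $K$ independent of $t$.

\medskip
({\it Contraction.}) Choose $R$ so that $\Omega_\pm\ge16K$ for $|\tilde x|\ge R$. Then choose $T$ so large that \eqref{doeblin} holds and $e^{-\gamma_0T}\le1/2$. If $m(0)$ has zero mass, its positive and negative parts each carry mass at least $\frac12|m(0)|_{L^1}-|m(0)|_\Omega/(16K)$ in $|\tilde x|\le R$. By \eqref{doeblin}, their images at time $T$ have in common at least $\alpha$ times this mass, which cancels. Thus
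\[
|m(T)|_{L^1}\le(1-\alpha)|m(0)|_{L^1}+\frac{\alpha}{8K}|m(0)|_\Omega.
\]
Together with \eqref{drift}, this shows that $|m|_{L^1}+\frac\alpha{2K}|m|_\Omega$ is multiplied in time $T$ by at most $\max\{1-\alpha/2,3/4\}$. The constants do not depend on the starting time, so iteration gives $|m(t)|_{L^1}\le Ce^{-\gamma_1t}|m(0)|_\Omega$ for some $\gamma_1>0$.

\medskip
({\it General data.}) Given $t$, cut $m(0)$ at $|\tilde x|=\gamma t$. Make both pieces of zero mass by transferring a multiple of a fixed probability density supported in $|\tilde x|\le1$. The inner piece has $\Omega$-norm at most $Ce^{\beta\gamma t}|m(0)|_{L^1}$. The outer piece has $L^1$ norm at most the last term of \eqref{lindecay}. Taking $\gamma=\gamma_1/(1+\beta)$ completes the proof.
\end{proof}

\section{Existence and convergence of smooth barriers}\label{s:smooth}

The barriers we need may carry large excess mass, so smallness is imposed on $\cR(V)$ rather than on $|V-\bV|_{L^1}$. With $C_2$ as in \eqref{damp}, set
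\[
\cN(V):=\max\Big\{|m|_{L^1},\ \frac1{2C_2}|m|_{L^\infty}\Big\},\qquad m:=\tfrac12F^2a_V\cR(V).
\]
Fix $T_0$ with $C_2e^{-\theta T_0/2}\le1/2$, and let $\cX=W^{1,1}\cap W^{1,\infty}$. We use the classical local theory for \eqref{diag}, see \cite{Da}: smooth data launch a smooth solution, depending smoothly on parameters, which continues as long as its $W^{1,\infty}$ norm is bounded and $h$ stays away from zero.

\begin{proposition}\label{p:global}
For $\delta_0$ fixed sufficiently small, there is $\delta_1>0$ with the following property. Let $V_0$ be smooth, with the same limits at $\pm\infty$ as $\bV$, and suppose that $\dist(V_0)\le3\delta_0/4$ and $\cN(V_0)\le\delta_1$. Then the solution $V$ with data $V_0$ is global, satisfies \eqref{close}, and is a $\theta$-barrier. Moreover,
\begin{equation}\label{Nmono}
\dist(V(t))\le\delta_0/2\quad(t\ge0),\qquad\cN(V(t))\le\cN(V_0)\quad(t\ge T_0),
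\end{equation}
and $\cN(V(t))\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
We first claim that if smooth pairs $V_n$ have the limits of $\bV$, $\dist(V_n)\le\delta_0$, and $\cN(V_n)\to0$, then $\dist(V_n)\to0$. Translate so that $h_{V_n}(0)=H(0)$; then $|V_n-\bV|_{W^{1,\infty}}\le C\delta_0$ for large $n$. With $m$ as in the definition of $\cN$, the mass equation is the identity $\d_xj_V=-(m_++m_-)$, so $j_{V_n}\to-J$ uniformly.

Given any sequence $x_n$, a subsequence of $V_n(\cdot+x_n)$ thus converges locally uniformly to a stationary solution with flux $-J$. Its depth solves \eqref{ode} on $\R$ and stays near $[H_R,H_L]$, so it is $H_L$, $H_R$, or a translate of $H$. If $x_n$ has a finite limit, the normalization identifies this solution as $\bV(\cdot+\lim x_n)$. If $x_n\to\pm\infty$, it stays within $C\delta_0$ of an endstate and hence equals it. In all cases $V_n(x_n)-\bV(x_n)\to0$ along a subsequence, which proves the claim.

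Now $V_t$ solves the linearized equations. As long as \eqref{close} holds, $L^1$ contraction and \eqref{damp} therefore give $\cN(V(t))\le C\cN(V_0)$, with $C=1$ if $t\ge T_0$. The limits at $\pm\infty$ are unchanged, since $V(t)-V_0$ is integrable and Lipschitz. For $\delta_1$ small we obtain $|V_t|_{L^\infty}\le\delta_0/2$ and, by the claim, $\dist(V(t))\le\delta_0/2$. By continuous induction, \eqref{close} holds for all time and the solution is global.

Finally, $\frac12F^2a_VV_t$ has mass $-\int\d_xj_V\,dx=0$. It tends to zero in $L^1$ by Proposition \ref{p:lin}, and then in $L^\infty$ by \eqref{damp} applied on $[t/2,t]$.
\end{proof}

\begin{proposition}\label{p:conv}
There are $\delta_2,\gamma>0$ with the following property. Let
\begin{equation}\label{form}
V_0=(1+P)\bV(\cdot-y)+v,\qquad|P'|_{L^1\cap L^\infty}+|v|_\cX\le\delta_2,
\end{equation}
where $y\in\R$, $P\in C_c^\infty(\R)$ is scalar, and $v$ is smooth. Then the solution $V$ with data $V_0$ is a global $\theta$-barrier, and
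\[
|V(t)-\bV(\cdot-y_\infty)|_\cX\to0,\qquad y_\infty:=\frac1{H_L-H_R}\int(h_{V_0}-H)\,dx.
\]
If $P=0$ and $y=0$, then moreover
\begin{equation}\label{smoothrate}
|V(t)-\bV(\cdot-y_\infty)|_{L^1}\le Ce^{-\gamma t}+C|v|_{L^1(|x|\ge\gamma t)}.
\end{equation}
\end{proposition}

\begin{proof}
We have $|P|_{L^\infty}\le\delta_2$. Since $s$ is homogeneous of degree zero in $(w,z)$,
\[
|\cR(V_0)|\le C\big(|P||\bV'(\cdot-y)|+|P'|+|v|+|v'|\big).
\]
Thus $\dist(V_0)+\cN(V_0)\le C\delta_2$, regardless of the length of the support of $P$, and Proposition \ref{p:global} applies.

It applies equally to the data $(1+\sigma P)\bV(\cdot-y')+\sigma v$, for $0\le\sigma\le1$ and $y'\in\R$. The mass $\int(h-H)\,dx$ of these data is a smooth function of $(\sigma,y')$, whose $y'$-derivative has a positive lower bound by \eqref{mono}. There is hence a smooth choice $y'=y_\sigma$, with $y_1=y$, that keeps the mass constant; necessarily $y_0=y_\infty$.

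Let $V^\sigma$ be the corresponding solutions. They join the stationary solution $\bV(\cdot-y_\infty)$ to $V$. Each $\frac12F^2a_{V^\sigma}\d_\sigma V^\sigma$ is an $L^1$ solution of \eqref{lin}, linearized about $V^\sigma$, with zero mass. By Proposition \ref{p:lin} and dominated convergence,
\[
|V(t)-\bV(\cdot-y_\infty)|_{L^1}\le\int_0^1|\d_\sigma V^\sigma(t)|_{L^1}\,d\sigma\to0.
\]
The uniform Lipschitz bound gives convergence in $L^\infty$. Then \eqref{nonchar} and $\cN(V(t))\to0$ give convergence in $\cX$.

If $P=0$ and $y=0$, then $y_\sigma$ and $\d_\sigma y_\sigma$ are $O(\delta_2)$, and $|\d_\sigma V^\sigma(x,0)|\le|v(x)|+Ce^{-\kappa|x|}$. In this case \eqref{lindecay} gives \eqref{smoothrate}, after decreasing $\gamma$.
\end{proof}

\section{Nonlinear stability}\label{s:non}

Let $U$ be as in Theorem \ref{main}, and set
\[
r_L=\sqrt{H_L},\qquad r_R=\sqrt{H_R},\qquad\tau(R):=e^{-\kappa R}+|v_0^*|_{L^1(|x|\ge R)}\quad(R\ge0).
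\]
Constants that may depend on $U$ are denoted by $C_U$. In proving \eqref{mainest} we may translate $U$ so that $x_\infty=0$. This shifts $v_0$ and adds to it a term $O(e^{-\kappa|x|})$, which affects \eqref{mainest} only through the constants.

\subsection{Decay of overshoot}\label{s:over}
The data may lie far above every translate of the profile. We first show that this excess disappears.

\begin{lemma}\label{l:ent}
There is a convex $g\in C^2(\R)$, with $g\ge0$ and $g'(0)=0$, such that $s\,\eta_{g'}\le0$ for all states, and $\eta_g(U)=0$ if and only if $U\preceq E(r_L)$.
\end{lemma}

\begin{proof}
Let $\chi_1$ be the kernel \eqref{ent} of the state $E(1)$. The kernel of $E(r)$ is then $r\chi_1(\xi/r)$. For $k>0$ let $K_\pm(k)=\int_{\pm\xi>k}\chi_1\,d\xi$, which is positive exactly when $k<\omega_\pm$. With $N=r_L\omega_+\omega_-$, define $g$ by
\[
g(0)=g'(0)=0,\qquad g''(\pm\xi)=\frac{K_\mp(N/\xi)}{\xi}\quad(\xi>0).
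\]
Then $g$ is convex, and its zero set is $[-r_L\omega_-,r_L\omega_+]$. This identifies the zero set of $\eta_g$. By Fubini's theorem,
\[
\eta_{g'}(E(r))=r^2\int_0^\infty\big(K_-(N/\xi)K_+(\xi/r)-K_+(N/\xi)K_-(\xi/r)\big)\frac{d\xi}\xi=0,
\]
because the substitution $\xi\mapsto Nr/\xi$ exchanges the two terms. For fixed $h$, the function $\eta_{g'}$ is nondecreasing in $u$, the function $s$ is decreasing in $u$, and both vanish at $u=\sqrt h$. Their product is therefore nonpositive.
\end{proof}

\begin{proposition}\label{p:over}
For each $\delta>0$ there is a regular time $t_*$ such that $U(t_*)\preceq E((1+\delta)r_L)$.
\end{proposition}

\begin{proof}
Since $U_0$ is bounded, $U_0\preceq E(r_0)$ for some $r_0>r_L$. By Lemma \ref{l:prof}(ii) and Corollary \ref{c:comp}, the same holds at all times.

The entropy $\eta_g$ of Lemma \ref{l:ent} is Lipschitz on the compact convex set $\{U\preceq E(r_0)\}$, as one sees by writing it as $\frac{2h}\pi\int_{-1}^1g(u+2a\xi)\sqrt{1-\xi^2}\,d\xi$. It vanishes along the profile by \eqref{mono}, so $\eta_g(U_0)\in L^1$. As $|\psi_g|\le C_U\eta_g$, \eqref{entineq} gives $\int\eta_g(U(t))\,dx\le\int\eta_g(U_0)\,dx$ at regular times.

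Put $H_\delta=(1+\delta/2)^2H_L$. By compactness, $\eta_g$ has a positive lower bound on $\{U\preceq E(r_0),\ h\ge H_\delta\}$. Hence at regular times the set $\{x:h(x,t)\ge H_\delta\}$ has measure at most some $L>0$ \emph{independent of $t$}. Fix $\phi\in C_c^\infty$ with $0\le\phi\le1/(2L)$ and $\int\phi=1$.

Suppose that $U(t_0)\preceq E(r)$ at a regular time, with $(1+\delta)r_L\le r\le r_0$. Then $\rho=r^2-h$ satisfies
\[
\phi*\rho(t_0)\ge\tfrac12(r^2-H_\delta)\ge\tfrac12\delta H_L\qquad\text{on }\R.
\]
By \eqref{lower}, applied in the frame $c=r$, there is a later regular time at which $U\preceq E(r-\eps')$. Here $\eps'>0$ is independent of $r$ and $t_0$. Finitely many such steps give the result.
\end{proof}

\subsection{A first barrier}

\begin{lemma}\label{l:first}
There are a regular time $t_*$ and a $\theta$-barrier $V^0$ on $[t_*,\infty)$, with data of the form \eqref{form}, such that $U\preceq V^0$, $\bV\preceq V^0$, and
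\begin{equation}\label{tails}
\int_{|x|\ge R+\Lambda t+C_U}\big((h_{V^0}-h)+(h_{V^0}-H)\big)(x,t)\,dx\le C_U\tau(R)
\end{equation}
for $R\ge0$ and $t\ge t_*$. Moreover, $|U(t)-\bU|_{L^1}\le C_U$ and $\int(h(x,t)-H(x))\,dx=0$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Take $t_*$ from Proposition \ref{p:over}, with $\delta$ a small multiple of $\delta_2$.

\medskip
({\it Far field for $t\le t_*$.}) Let $L=\Lambda_Ut_*+1$, let $0\le\phi_1\in C_c^\infty$ equal $1$ on $[-L-1,L+1]$, and set
\[
B:=A\big(\phi_1*v_0^*+1/\cosh\kappa x\big),
\]
with $A$ a large constant. Then $B$ is smooth, $B\in\cX$, and $B,B'\to0$ at infinity. Also $|B|_{L^1(|x|\ge R+C_U)}\le C_U\tau(R)$.

The essential supremum of $|v_0|$ on $[x-L,x+L]$ is at most $\int_{x-L}^{x+L}v_0^*$. So for large positive $x$ we have on this interval $U_0\preceq E(r)$, where
\[
r=r_R+C\int_{x-L}^{x+L}v_0^*+C_Ue^{-\kappa x}.
\]
By Corollary \ref{c:comp}, whose proof for a constant barrier is the same in every frame, $U\preceq E(r)$ on $(x-1,x+1)$ for $t\le t_*$. The same argument applies near $-\infty$. For $A$ and $R_1$ large, therefore,
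\begin{equation}\label{far}
U(x,t)\preceq\bV(x)+B(x)\one\qquad\text{for }|x|\ge R_1,\quad0\le t\le t_*.
\end{equation}
In this region put $\varrho=(h_{\bV+B\one}-h)+B$. The pointwise part of Lemma \ref{l:gap} gives $\varrho\ge0$ and $|U-\bU|\le C\varrho$. Since $\varrho_t-(j+J)_x=0$ with $|j+J|\le C\varrho$, the function $\varrho$ obeys an estimate of the form \eqref{tail} for $R\ge R_1$. As $\varrho(\cdot,0)\le C(B+|v_0|)$, we find
\begin{equation}\label{far2}
|U(t)-\bU|_{L^1(|x|\ge R+C_U)}\le C_U\tau(R),\qquad0\le t\le t_*.
\end{equation}

\medskip
({\it The barrier.}) For $R_2\ge R_1$ large, choose a smooth cutoff $0\le\zeta\le1$, equal to $1$ for $|x|\ge R_2$, with $|\zeta B\one|_\cX\le\delta_2/2$. Choose $0\le P\in C_c^\infty$ equal to $2\delta$ on $[-R_2,R_2]$, with $|P'|_{L^1\cap L^\infty}\le\delta_2/2$. Finally choose $y\ge0$ so large that $E((1+\delta)r_L)\preceq(1+2\delta)\bV(\cdot-y)$ on $[-R_2,R_2]$. Set
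\[
V^0(t_*):=(1+P)\bV(\cdot-y)+\zeta B\one.
\]
This lies above $\bV$ by \eqref{mono}. It lies above $U(t_*)$, by Proposition \ref{p:over} for $|x|\le R_2$ and by \eqref{far} for $|x|\ge R_2$. By Proposition \ref{p:conv} it launches a global $\theta$-barrier, and both orderings persist by Corollary \ref{c:comp}.

Estimate \eqref{tails} holds at $t_*$ by \eqref{far2}, and afterwards by \eqref{tail}. The $L^1$ bound follows from \eqref{far2} for $t\le t_*$, and from conservation of the two gaps for $t\ge t_*$. Given this bound, the mass equation shows that $\int(h-H)\,dx$ keeps its initial value, which is zero.
\end{proof}

\subsection{Lowering the barrier}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0\le\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$, and $T=\max\{T_0,1/\theta+2\}$. Let $\eps_0$ be given by Proposition \ref{p:harnack} for time intervals of length $T+1$.

Suppose that $V$ is a $\theta$-barrier lying above $U$ from a regular time $t'$ on, with finite gap $\ell$. Pick a regular time $t''\in[t'+T,t'+T+1]$ and, for $0<\eps\le\eps_0$, define the smooth \emph{lowered data}
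\[
\widetilde V:=V(t'')-\eps\big(\phi*(h_V-h)(t')\big)\one.
\]
By \eqref{lower}, and since $h_V=F^2(W+Z)^2/16$,
\begin{equation}\label{step}
U(t'')\preceq\widetilde V\preceq V(t''),\qquad|\widetilde V-V(t'')|_\cX\le C\eps\ell,\qquad
\int\big(h_{\widetilde V}-h(t'')\big)\,dx\le\Big(1-\frac\eps C\Big)\ell.
\end{equation}
If $\widetilde V$ launches a global $\theta$-barrier, both orderings persist by Corollary \ref{c:comp}. Note also that, because $\int(h-H)\,dx=0$, the asymptotic shift in Proposition \ref{p:conv} of a barrier with gap $\ell$ is $y_\infty=\ell/(H_L-H_R)$.

\medskip
({\it Reduction to a small gap.}) Start with $V^0$, of gap $\ell_0$, and fix $\eps\le\eps_0$ with $C\eps\ell_0\le\delta_2/2$. By Proposition \ref{p:conv} we may wait until the current barrier stays within $\delta_2/2$ in $\cX$ of a translate of $\bV$, and then lower it. By \eqref{step} the lowered data are again of the form \eqref{form}, now with $P=0$, so the procedure can be repeated. The gaps decrease geometrically.

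Thus, given any $\delta_3>0$, finitely many steps and a final wait produce a $\theta$-barrier $V^1$ and a regular time $t_1$ such that the gap $\ell_1$ is at most $\delta_3$ and
\begin{equation}\label{V1}
U\preceq V^1\preceq V^0,\qquad|V^1(t)-\bV|_\cX\le\delta_3\qquad\text{for all }t\ge t_1.
\end{equation}
This already proves that $U(t)-\bU\to0$ in $L^1$.

\medskip
({\it Lowering without waiting.}) Fix $\delta_3$ small, depending only on $F,H_L,H_R$. Given $V^n$ and $t_n$, $n\ge1$, lower $V^n$ with $\eps=\eps_0$ and $t'=t_n$. Let $t_{n+1}=t''$, and let $V^{n+1}$ be the solution issued from the lowered data.

We check inductively that Proposition \ref{p:global} applies at each step. By \eqref{step}, the gaps satisfy $\ell_n\le(1-\eps_0/C)^{n-1}\delta_3$. The quantity $a_V\cR(V)$ is a smooth function of $(V,V_x)$, so \eqref{Nmono} and \eqref{step} give
\begin{gather*}
\dist(V^{n+1}(t_{n+1}))\le\delta_0/2+C\ell_n\le3\delta_0/4,\\
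\cN(V^{n+1}(t_{n+1}))\le\cN(V^n(t_n))+C\ell_n\le\cN(V^1(t_1))+C\sum_{i=1}^n\ell_i\le C\delta_3\le\delta_1.
\end{gather*}
Hence all $V^n$ are global $\theta$-barriers, and $U\preceq V^n\preceq V^1\preceq V^0$ for $t\ge t_n$.

By this ordering and Lemma \ref{l:gap}, $|V^1-V^n|_{L^1}\le C\ell_1$. So $|V^n(t_n)-\bV|_{L^1}\le C\delta_3$ by \eqref{V1}. The Lipschitz bound and \eqref{nonchar} then give
\[
|V^n(t_n)-\bV|_\cX\le C\delta_3^{1/2}\le\delta_2.
\]
We may therefore apply \eqref{smoothrate} to $V^n$. Since $|U-(h_{V^n},q_{V^n})|_{L^1}\le C\ell_n$, and the asymptotic shift of $V^n$ is $O(\ell_n)$, we obtain for $t\ge t_n$
\begin{equation}\label{final}
|U(t)-\bU|_{L^1}+|V^n(t)-\bV|_{L^1}\le C\ell_n+Ce^{-\gamma(t-t_n)}+C|V^n(t_n)-\bV|_{L^1(|x|\ge\gamma(t-t_n))}.
\end{equation}

\medskip
({\it The rate.}) The orderings $U\preceq V^n\preceq V^0$ and $\bV\preceq V^0$ imply
\[
|V^n-\bV|\le C(h_{V^0}-h)+C(h_{V^0}-H).
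\]
Let $\vartheta=\gamma/(4\gamma+4\Lambda)$. For $t\ge C_U$, choose $n$ with $\vartheta t-T-1\le t_n\le\vartheta t$. Then
\[
\gamma(t-t_n)\ge\gamma t/2+\Lambda t_n+C_U,
\]
so by \eqref{tails} the last term of \eqref{final} is at most $C_U\tau(\gamma t/2)$. Since $n\ge\vartheta t/(T+1)-C_U$, the other two terms decay exponentially in $t$, at a rate depending only on $F,H_L,H_R$. After decreasing $\gamma$, this is the first estimate in \eqref{mainest}. The second follows from $h\le h_{V^n}$ and $|V^n-\bV|_{L^\infty}^2\le C|V^n-\bV|_{L^1}$. For $t\le C_U$, both follow from Lemma \ref{l:first} and boundedness of $U$.

\medskip
({\it Small data.}) Here we do not translate $U$. Let $0\le\phi_1\in C_c^\infty$ equal $1$ on $[-1,1]$, so that $|v_0|\le\phi_1*v_0^*$ and $|\phi_1*v_0^*|_\cX\le C|v_0^*|_{L^1}$. If $|v_0^*|_{L^1}$ is small, the data $\bV+C(\phi_1*v_0^*)\one$ lie above both $U_0$ and $\bV$. By Proposition \ref{p:conv} they launch a global barrier. Its gaps to $U$ and to $\bU$ are at most $C|v_0^*|_{L^1}$, and the last assertion of the theorem follows from Corollary \ref{c:comp} and Lemma \ref{l:gap}.
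\end{proof}

\appendix
\section{Existence of entropy solutions}\label{s:exist}

The following is the standard vanishing viscosity construction. We include it because the friction term is singular at $h=0$.

\begin{proposition}
For $0<F<2$ and bounded data $U_0$, there is a global entropy solution of \eqref{sv}.
\end{proposition}

\begin{proof}
Work in the original frame. Add $\eps U_{xx}$ to the right side of \eqref{sv}, replace $s$ by $s_\eps=(h-u|u|)/(h+\eps)$, mollify the data, and add $\eps$ to the initial depth. The resulting data lie in $\{U\preceq E(r)\}$ for some $r$ independent of $\eps\le1$. On the side $w=r\omega_+$ of this convex set we have $f\ge F$, so $s_\eps\le0$. On the side $z=r\omega_-$ we have $f\le F$, so $s_\eps\ge0$. The set is therefore invariant \cite{CCS}. Since $u$ is bounded, the viscous mass equation keeps $h$ positive, and there is a global smooth solution $U^\eps$, as in \cite{DP}. For $g\in C^2$ it satisfies
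\begin{equation}\label{visc}
\d_t\eta_g+\d_x\psi_g=s_\eps\eta_{g'}+\eps\d_x^2\eta_g-\eps D^2\eta_g(U^\eps_x,U^\eps_x).
\end{equation}
The first term on the right is uniformly bounded, since $|\eta_{g'}|\le Ch$.

For $g=\xi^2/2$ the quadratic form in \eqref{visc} equals $hu_x^2+h_x^2/F^2$. This controls $|U^\eps_x|^2$. It also controls $|D^2\eta_g(U^\eps_x,U^\eps_x)|$ for any $g\in C^2$, because $C\xi^2\pm g$ is convex on the relevant interval. Hence the last term of \eqref{visc} is bounded in $L^1_{loc}$, and the second tends to zero in $H^{-1}_{loc}$. By Murat's lemma, the left side is precompact in $H^{-1}_{loc}$ for every $g\in C^2$. The compactness theorem of \cite{LPS} (see also \cite{CL}) states that a uniformly bounded family with this property has a subsequence converging almost everywhere. Call the limit $U$.

Where $h>0$, all source terms converge pointwise. Along a further subsequence the friction term converges weakly-$*$ to a bounded function, so $U$ is a weak solution. Where $h=0$, for convex $g$ with $g'(0)=0$,
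\[
s_\eps\eta_{g'}(U^\eps)=\frac{h^\eps}{h^\eps+\eps}\big(-u^\eps|u^\eps|g'(u^\eps)+o(1)\big)\le o(1).
\]
Thus \eqref{entineq} follows from \eqref{visc} and Fatou's lemma for $g\in C^2$, and by approximation for $g\in C^1$.
\end{proof}

\end{document}
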